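\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}^1}
\def\p{\mathfrak{p}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\bE{\overline{\mathcal{E}}}
\def\fb{\bar f}
\newcommand{\dd}[1]{\partial^{[#1]}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{On the ramification of $G$-functions modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

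\begin{document}

\begin{abstract}
We study the reductions modulo $p$ of solutions of Fuchsian equations with rational exponents and generic $p$-adic radius of convergence $1$. Neither a geometric origin nor a Frobenius structure is assumed. We prove that if such a reduction is algebraic, with ramification indices at most $p/C$, then it has only the singularities allowed by the exponents. The constant $C$ is independent of the accessory parameters and of the position of the singular points. Over a number field, we deduce a criterion for the vanishing of the $p$-curvature. When the radius is $1$ at almost all primes, we also show that a transcendental solution has degree at least $cp$ modulo $p$, which is optimal. For equations of order two with an integral solution, the assumption on the radius is automatic.
\end{abstract}

\maketitle

\section{Introduction}

Reduction modulo primes is a classical way to prove that a power series is transcendental. Let $K$ be a number field and let $f\in K[[z]]$. Given a prime $\p$ of $K$ at which all the coefficients of $f$ are integral, with residue field $\kappa$ of characteristic $p$, set
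$$d_\p(f)=[\kappa(z)(f\bmod\p):\kappa(z)]\in\N\cup\{\infty\}.$$
If $f$ is algebraic, then $d_\p(f)$ is bounded. One can therefore prove transcendence by showing that these degrees are unbounded, see \cite{WS89,AGS98}. We are interested in the converse problem: \emph{does this test detect every transcendental $G$-function that is integral at almost all primes?} Recall that a $G$-function is a series that satisfies a linear differential equation over $K(z)$, and for which the conjugates and the common denominator of the first $n$ coefficients grow at most geometrically. The main families to keep in mind are
\begin{itemize}
\item (Case D, diagonals) diagonals of algebraic power series in several variables;
\item (Case P, periods) more generally, solutions of differential equations coming from geometry, in the sense of \cite{And89};
\item (Case A, accessory parameters) $G$-functions that are integral at almost all primes and satisfy a homogeneous equation of order two, with any number of singular points.
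\end{itemize}
A positive answer in Case D was conjectured by van der Poorten \cite{vdP93}. The series of Case A are expected to come from geometry, by the Bombieri--Dwork conjecture, but this is not known.

Much work has been devoted to upper bounds. In Case D, the degree $d_\p(f)$ is finite by the theorems of Furstenberg and Deligne \cite{Fur67,Del84}. Adamczewski and Bell \cite{AB13} showed that it is at most polynomial in $p$, and the exponent was improved in \cite{ABC26}. Vargas-Montoya \cite{VM21} obtained bounds for equations with a strong Frobenius structure. The published lower bounds that we know of rely on an explicit relation between $f(z)$ and its Frobenius transforms. This is so for series satisfying congruences of Lucas type \cite{WS89,AGS98,AB13,ABD19} and for hypergeometric series \cite{CFV25}. No such relation is available in Case A, where the reductions are not even known to be algebraic.

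Our only assumption will be that the minimal differential operator of $f$ is \emph{solvable}, that is, has generic radius of convergence $1$ (Definition~\ref{def:solv}). This holds at almost all primes in each of the three cases.

\begin{thmintro}[Theorem \ref{thm:degree}]
Let $f\in K[[z]]$ be a transcendental solution of a linear differential equation over $K(z)$. Assume that its minimal operator is solvable at almost all primes. Then there exists $c>0$ such that $d_\p(f)\geq cp$ for every prime $\p$ at which $f$ is integral.
\end{thmintro}

The order of magnitude is optimal. Indeed, the transcendental series $f=\sum\binom{2n}{n}^2z^n$ satisfies $f\equiv A_pf^p \bmod p$ for a polynomial $A_p$, so that $d_p(f)\leq p-1$. Some assumption on the operator is needed, since $\sum n!\,z^n$ is a polynomial modulo every prime. The Bombieri--Dwork conjecture predicts that our assumption holds for every $G$-function. We do not prove this, so for arbitrary $G$-functions of order at least three our answer remains conditional on solvability.

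The theorem is deduced from a statement about one prime, Theorem~\ref{thm:local}, which concerns ramification indices and is uniform in the equation. We will illustrate it on the recurrence
\begin{equation}\label{eq:zagier}
(n+1)^2u_{n+1}=(an^2+an+\lambda)u_n-bn^2u_{n-1},\qquad u_0=1,\quad u_{-1}=0.
\end{equation}
Its integral solutions were studied by Zagier \cite{Zag09}, and its $p$-adic study is part of Dwork's accessory parameter problem \cite{Beu02}. We obtain an absolute constant $C$ with the following property. Let $a,b,\lambda\in\Z_p$ with $b(a^2-4b)\in\Z_p^*$, and assume that all the $u_n$ are in $\Z_p$. Then $\sum u_nz^n \bmod p$ is either transcendental or has a ramification index greater than $p/C$.

The paper is organized as follows. Section~\ref{sec:prelim} recalls the notion of solvability and sets up the framework. In Section~\ref{sec:lattices}, we construct lattices that are stable under the divided derivatives up to a large order, and we obtain a zero lemma modulo $p$. This construction is related to Frobenius antecedents \cite{CD94} and to Higgs--de Rham flows \cite{LSZ19}. It uses modifications of vector bundles in the manner of Langton \cite{Lan75}, and a Fuchs relation, as do the zero lemmas of \cite{BB85}. Section~\ref{sec:local} contains the proof of the local theorem. In Section~\ref{sec:global}, we return to number fields and treat the $p$-curvature and the degree. Section~\ref{sec:appli} gives the application to the three cases above.

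\subsection*{Notations and conventions}
We write $\N=\{0,1,\dots\}$, $\partial=d/dz$ and $\dd m=\partial^m/m!$. ``Almost all'' means all but finitely many. Given a prime number $p$, we let $k$ be an algebraic closure of $\mathbb F_p$, $O$ its ring of Witt vectors, and $F=O[1/p]$. The letter $q$ always denotes a power of $p$. The exponents of an operator at $\infty$ are taken with respect to $1/z$.

\section{Differential algebra}\label{sec:prelim}

\subsection{Divided derivatives}
Let $\cB\subset F((z))$ be the fraction field of $O[[z]]$. The prime element $p$ of $O[[z]]$ defines an absolute value on $\cB$, with $|p|=1/p$. Its valuation ring $\cB^0$ has residue field $k((z))$, and we denote the reduction map by a bar. On $F(z)$, this absolute value is the Gauss norm. Its valuation ring $R=F(z)\cap\cB^0$ has residue field $k(z)$.

The Taylor morphism $g\mapsto\sum_m(\dd mg)X^m$ maps $O[[z]]$ to $O[[z]][[X]]$, and hence $\cB^0$ to $\cB^0[[X]]$. So the $\dd m$ preserve $\cB^0$, and they induce the Hasse derivatives on $k((z))$. We have
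$$\dd m(gh)=\sum_{i+j=m}\dd ig\,\dd jh,\qquad \dd i\dd j=\binom{i+j}{i}\dd{i+j}.$$
If $m=\sum m_ip^i$ is written in base $p$, Legendre's formula gives
\begin{equation}\label{eq:digits}
\dd m\in\Z_p^*\cdot\prod_i\big(\dd{p^i}\big)^{m_i}.
\end{equation}
We will use Lucas' theorem in the following form. If $x\in\Z_p$ and $x_q$ is the digit of $q$ in its $p$-adic expansion, then
\begin{equation}\label{eq:lucas}
\binom{x}{jq}\equiv\binom{x_q}{j}\bmod p\qquad(0\leq j<p).
\end{equation}
In particular, if $x\not\equiv y\bmod pq$, then $\binom xm\not\equiv\binom ym\bmod p$ for some $m\leq q$.

\subsection{Solvable operators}
We refer to \cite{DGS94} for this subsection. Let $L\in F(z)[\partial]$ be monic of order $r\geq1$. Define $g_{m,i}\in F(z)$ by
$$\dd m\equiv\sum_{i=0}^{r-1}g_{m,i}\partial^i\mod F(z)[\partial]L.$$
The $r$ series $\sum_m g_{m,i}X^m$ form a basis of solutions of $L$ at the generic point, that is, of the operator obtained by replacing $z$ with $z+X$ and $\partial$ with $d/dX$.

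\begin{defn}\label{def:solv}
The operator $L$ is \emph{solvable} if these series converge for $|X|<1$.
\end{defn}

\begin{thm}[Dwork--Robba \cite{DR80}]\label{thm:DR}
If $L$ is solvable, there is a constant $c_L$ such that $|g_{m,i}|\leq c_Lm^{r-1}$ for all $m\geq1$ and all $i$.
\end{thm}

The following observation is standard.

\begin{lem}\label{lem:order2}
Let $L$ be Fuchsian of order at most two, with its finite singularities in $O$ and its exponents in $\Z_p$. If $L$ has a nonzero solution $f\in O[[z]]$, then it is solvable.
\end{lem}

\begin{proof}
The series $y=f^{-1}\sum_m(\dd mf)X^m$ is a solution at the generic point, and it is a unit of $\cB^0[[X]]$. This settles the case of order one. In order two, the coefficient of $\partial$ in $L$ is $\sum_s\alpha_s/(z-s)$ with $s\in O$ and $\alpha_s\in\Z_p$. The Wronskian at the generic point is therefore $\omega=\prod_s(1+X/(z-s))^{-\alpha_s}\in R[[X]]$. A second solution is $y\int \omega y^{-2}dX$, and it converges for $|X|<1$.
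\end{proof}

\subsection{The framework}\label{sec:frame}
Fix positive integers $r,\tau,N$, and put $\delta=\tau-1$. Until the end of Section~\ref{sec:local}, we consider a prime $p>N$ and the following data.
\begin{itemize}
\item A monic polynomial $T\in O[z]$ of degree $\tau$, with separable reduction. We let $S\subset O\cup\{\infty\}$ consist of its roots and of $\infty$.
\item A solvable Fuchsian operator $L\in F(z)[\partial]$, monic of order $r$, with no singularity outside $S$. For $s\in S$, the set $E_s$ of its exponents at $s$ is assumed to lie in $\frac1N\Z\cap[-N,N]$.
\item A solution $f\in O[[z]]$ of $L$ such that $f,f',\dots,f^{(r-1)}$ are linearly independent over $F(z)$.
\end{itemize}
The constants $C,C_0,C_1$ depend only on $r,\tau,N$. We say that $p$ is \emph{large} if it exceeds a constant depending only on $r,\tau,N$.

We identify $\PP(k)$ with a set of representatives in $O\cup\{\infty\}$ that contains $S$. For $s$ in this set, let $t_s=z-s$ if $s$ is finite, $t_\infty=1/z$, and $\theta_s=t_s\,d/dt_s$. We put $E_s=\{0\}$ when $s\notin S$. For finite $s$ we have $\binom{\theta_s}{m}=t_s^m\dd m$. For $m\geq1$, the operator $\binom{\theta_\infty}{m}=\binom{-z\partial}{m}$ is an integral linear combination of the $z^j\dd j$, $1\leq j\leq m$. For $n\in\Z$, we have the identity of operators
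\begin{equation}\label{eq:vdm}
\binom{\theta_s}{m}\,t_s^n=t_s^n\sum_{j=0}^m\binom{n}{m-j}\binom{\theta_s}{j}.
\end{equation}

\begin{ex}\label{ex1}
Consider \eqref{eq:zagier} with $a,b,\lambda\in O$ and $b(a^2-4b)\in O^*$. Assume that $f=\sum u_nz^n$ lies in $O[[z]]$. It satisfies
$$\big(z(1-az+bz^2)f'\big)'+(bz-\lambda)f=0.$$
The exponents are $0,0$ at the three finite singularities and $1,1$ at $\infty$. The function $f'/f$ is not rational, for the residues of $(f'/f)dz$ would then have a positive sum. By Lemma~\ref{lem:order2}, we are in the above framework, with $(r,\tau,N)=(2,3,1)$.
\end{ex}

\subsection{Vector bundles and lattices}
Let $M=\bigoplus_{i<r}F(z)f^{(i)}\subset\cB$. Let $\cV$ be the vector bundle on $\PP_F$ with generic fiber $M$ that has the basis $(T^if^{(i)})_{i<r}$ on the affine line and the basis $(z^if^{(i)})_{i<r}$ at $\infty$. Then
$$\cV\simeq\bigoplus_{i<r}\cO(-i\delta),\qquad -\delta r^2\leq\deg\cV\leq0.$$
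By Fuchs' criterion, $\theta_s$ preserves the stalk of $\cV$ at $s$, and its set of eigenvalues on the fiber is $E_s$. At a closed point outside $S$, the stalk is preserved by $\partial$.

All twists are taken at $\infty$. The operator $T^m\dd m$ maps the sheaf $\cV(n)$ to $\cV(n+m\delta)$. For $n\geq0$, put
$$V_n=H^0(\cV(n))\subset M,\qquad V_n^0=V_n\cap\cB^0.$$
Since $F$ is complete, $V_n^0$ is a free $O$-module of rank $\dim V_n\leq r(n+1)$. Note that $f\in V_0^0$ and that $T$ is a unit of $R$.

A \emph{lattice} is a free $R$-submodule $\cE\subset M$ of rank $r$. The local sections of $\cV$ that belong to $\cE$ form a reflexive coherent sheaf on the regular surface $\PP_O$, and so a vector bundle (compare \cite{Lan75}). We denote its special fiber by $\bE$. This is a vector bundle on $\PP_k$ with generic fiber $\cE/p\cE$, and we write
$$\bE\simeq\bigoplus_{i=1}^r\cO(a_i),\qquad a_1\geq\dots\geq a_r,\qquad\sum a_i=\deg\cV.$$
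We say that $\cE$ is \emph{generated in degree $n$} if it is generated over $R$ by $V_n\cap\cE$.

\begin{lem}\label{lem:gen}
Let $n\geq 0$. The lattice $\cE$ is generated in degree $n$ if and only if $a_r\geq-n$. In this case, $a_1\leq(r-1)n$ and the map $V_n\cap\cE\to H^0(\bE(n))$ is surjective.
\end{lem}

\begin{proof}
If $\cE$ is generated in degree $n$, the global sections of $\bE(n)$ span its generic fiber, so $a_r\geq-n$. Conversely, if $a_r\geq-n$, then $\bE(n)$ is globally generated and $H^1(\bE(n))=0$. Its global sections thus lift to $V_n\cap\cE$, and the lifts generate $\cE$ by Nakayama's lemma. The bound on $a_1$ follows from $\sum a_i\leq0$.
\end{proof}

\section{Stable lattices}\label{sec:lattices}

\begin{defn}
A lattice $\cE$ is \emph{$q$-stable} if it is preserved by $\dd m$ for all $m\leq q$. A subbundle of $\bE$ is then called \emph{$q$-stable} if its generic fiber is preserved by the same operators.
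\end{defn}

By \eqref{eq:digits}, these objects are in fact preserved by $\dd m$ for all $m<pq$. The factor $p$ gained here is the source of all our estimates.

\subsection{Exponents and degrees}
The derivation $\partial$ acts on $\bigwedge^\rho M$. If $\cE$ is $q$-stable, the Leibniz rule shows that the $\dd m$, $m<pq$, act on $\bigwedge^\rho\cE$ and on its reduction.

\begin{lem}\label{lem:residue}
Let $\cE$ be $q$-stable, let $s\in\PP(k)$ and let $1\leq\rho\leq r$. Let $\mu\in\Z_p$ be congruent modulo $pq$ to no sum of $\rho$ elements of $E_s$. Then there is a polynomial $\Pi\in\Z_{(p)}\big[\binom Xm:m\leq q\big]$ such that $\Pi(\mu)\in\Z_p^*$ and
$$\Pi(\theta_s)\,\big({\textstyle\bigwedge^\rho}\bE\big)_s\subset t_s\big({\textstyle\bigwedge^\rho}\bE\big)_s.$$
\end{lem}

\begin{proof}
For each sum $\varepsilon$ of $\rho$ elements of $E_s$, repetitions being allowed, choose $m_\varepsilon\leq q$ with $\binom{\mu}{m_\varepsilon}\not\equiv\binom{\varepsilon}{m_\varepsilon}\bmod p$. Put $r'=\binom r\rho$ and
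$$\Pi(X)=\prod_\varepsilon\left(\binom X{m_\varepsilon}-\binom\varepsilon{m_\varepsilon}\right)^{r'}.$$
Then $\Pi(\mu)$ is a unit. Let $\Lambda$ be the stalk, at the point $s$ of the special fiber, of the $\rho$-th exterior power of the bundle attached to $\cE$. It is the intersection of $\bigwedge^\rho\cE$ with the stalks of $\bigwedge^\rho\cV$ at the closed points of $\PP_F$ that specialize to $s$. None of these points is in $S$, except possibly $s$ itself. So the $\binom{\theta_s}m$, $m\leq q$, preserve $\Lambda$. By \eqref{eq:vdm}, they also preserve $t_s\Lambda$.

The free $O$-module $\Lambda/t_s\Lambda$ embeds in the fiber of $\bigwedge^\rho\cV$ at $s$. The characteristic polynomial of $\theta_s$ on this fiber divides $\Pi$. Hence $\Pi(\theta_s)\Lambda\subset t_s\Lambda$, and it remains to reduce modulo $p$.
\end{proof}

The next lemma is a Fuchs relation modulo $pq$. We put $C_0=rN(\tau+1)$.

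\begin{lem}\label{lem:fuchs}
Let $\cE$ be $q$-stable and let $\cG$ be a nonzero $q$-stable subbundle of $\bE$. Then $\deg\cG\equiv-\varepsilon\bmod pq\Z_p$ for some $\varepsilon\in\frac1N\Z\cap[-C_0,C_0]$.
\end{lem}

\begin{proof}
Let $\rho$ be the rank of $\cG$ and let $\cE'=\bigwedge^\rho\cE$. By Theorem~\ref{thm:DR} and the Leibniz rule, $\dd m\cE'\subset p^{-\nu(m)}\cE'$, where $\nu(m)$ grows at most logarithmically in $m$. For a power $P\leq q$ of $p$, including $P=1$, we have
$$\big(\dd P\big)^j=\frac{(Pj)!}{(P!)^j}\,\dd{Pj}.$$
The coefficient has the same $p$-adic valuation as $j!$, which grows linearly in $j$. So these operators $\dd P$ are nilpotent on $\cE'/p\cE'$. They commute, and they preserve the generic fiber of $\det\cG$. Therefore they all kill some nonzero rational section $g$ of $\det\cG$. By \eqref{eq:digits}, $\dd mg=0$ for $0<m\leq q$.

For $s\in\PP(k)$, let $g_s=t_s^{n_s}g$ be a generator of $\det\cG$ at $s$. By \eqref{eq:vdm}, we have $\binom{\theta_s}mg_s=\binom{n_s}mg_s$ for $m\leq q$. Since $\cG$ is a subbundle, $g_s\notin t_s(\bigwedge^\rho\bE)_s$. Lemma~\ref{lem:residue} shows that $n_s$ is congruent modulo $pq$ to a sum $\varepsilon_s$ of $\rho$ elements of $E_s$. As $\deg\cG=-\sum_sn_s$, we may take $\varepsilon=\sum_{s\in S}\varepsilon_s$.
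\end{proof}

\begin{lem}\label{lem:gap}
There is an integer $C_1$ such that, for $p$ large, every $q$-stable lattice generated in some degree $n\leq pq/C_1$ is generated in degree $C_1q$.
\end{lem}

\begin{proof}
Assume that $a_j-a_{j+1}>\delta q$ for some $j$, and let $\cG=\bigoplus_{i\leq j}\cO(a_i)$. We prove by induction on $m\leq q$ that $\dd m$ preserves the generic fiber of $\cG$. If the operators of smaller order do, the Leibniz rule shows that
$$T^m\dd m:\cG\longrightarrow(\bE/\cG)(m\delta)$$
is $\cO$-linear. It vanishes because $a_j>a_{j+1}+m\delta$. So $\cG$ is $q$-stable.

Let $\varepsilon$ be given by Lemma~\ref{lem:fuchs}. The integer $N(\deg\cG+\varepsilon)$ is divisible by $pq$. By Lemma~\ref{lem:gen}, its usual absolute value is at most $N(r^2n+C_0)$. This is less than $pq$ if $p\geq C_1>N(r^2+C_0)$. Hence $\deg\cG=-\varepsilon$, and
$$a_j\leq\frac{\deg\cG}{j}\leq C_0,\qquad a_{j+1}\geq\frac{\deg\cV-\deg\cG}{r-j}\geq-\delta r^2-C_0.$$
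We have thus shown that $a_j-a_{j+1}\leq\delta q+\delta r^2+2C_0$ for every $j$. Since $a_1\geq-\delta r$, we get $a_r\geq-C_1q$ for a suitable $C_1$. We conclude with Lemma~\ref{lem:gen}.
\end{proof}

\subsection{A zero lemma modulo $p$}
If a $q$-stable lattice $\cE$ is contained in $\cB^0$, reduction induces a $k(z)$-linear map
$$\varphi:\cE/p\cE\longrightarrow k((z))$$
that commutes with the $\dd m$, $m<pq$. In general, $\varphi$ is not injective. We now choose $\cE$ so that the kernel contains no section of small degree.

\begin{prop}\label{prop:zero}
Assume that $p$ is large. For infinitely many $q$, there is a $q$-stable lattice $\cE\subset\cB^0$ such that
\begin{enumerate}
\item $\cE$ contains $f$ and is generated in degree $C_1q$;
\item $\varphi$ is injective on $H^0(\bE(n))$ for all $n\leq pq/(2C_1)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $m\geq r$, let $\cF_m=\sum_{i<m}R\,\dd if$. This is a lattice contained in $\cB^0$ and generated in degree $m\delta$. By Theorem~\ref{thm:DR}, the length of $\cF_{p^j}/\cF_r$ is at most $r(r-1)j$ plus a quantity independent of $j$. So there are infinitely many $q\geq r$ such that $\cF_{pq}/\cF_q$ has length at most $r(r-1)$. Fix one of them.

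As $p>r^2$, we have $\cF_{iq}=\cF_{(i+1)q}$ for some $1\leq i\leq r^2$. By the Leibniz rule, $\cF_{iq}$ is $q$-stable. It is generated in degree $r^2\delta q\leq pq/C_1$, and hence in degree $C_1q$ by Lemma~\ref{lem:gap}. The set of $q$-stable lattices contained in $\cB^0$ and generated in degree $C_1q$ is therefore nonempty. All its elements lie in the finitely generated $R$-module $R\cdot V^0_{C_1q}$, so it has a maximal element $\cE$.

Let $n=\lfloor pq/(2C_1)\rfloor$. Since $p$ is large, $n\geq C_1q$ and $n+r\delta q\leq pq/C_1$. We claim that
\begin{equation}\label{eq:sat}
V_n^0\subset\cE.
\end{equation}
Otherwise, there is $v\in V_n^0\setminus\cE$ with $pv\in\cE$. Consider the lattices
$$\cE_i=\cE+\sum_{m<iq}R\,\dd mv\qquad(1\leq i\leq p).$$
They contain $\cE$ strictly, and they lie in $\cB^0\cap p^{-1}\cE$. As $p^{-1}\cE/\cE$ has length $r$, we have $\cE_i=\cE_{i+1}$ for some $1\leq i\leq r$. Then $\cE_i$ is $q$-stable and generated in degree $n+r\delta q$. By Lemma~\ref{lem:gap}, it is generated in degree $C_1q$. This contradicts the maximality of $\cE$, and proves \eqref{eq:sat}. In particular, $f\in\cE$.

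It suffices to prove (2) for this value of $n$. By Lemma~\ref{lem:gen}, a section of $\bE(n)$ is the class of some $v\in V_n\cap\cE$. If it is killed by $\varphi$, then $v/p\in V_n^0\subset\cE$, so the section is zero.
\end{proof}

\section{Algebraic reductions}\label{sec:local}

In this section, we assume that $\fb\in k[[z]]$ is nonzero and algebraic over $k(z)$. Since $k((z))$ is separable over $k(z)$, so is $\mathbf F=k(z,\fb)$. Let $w$ be the largest ramification index of $\mathbf F/k(z)$, and assume that $w<p$.

A \emph{branch} at $s\in\PP(k)$ is a $k(z)$-embedding $\iota:\mathbf F\to k((t_s^{1/e}))$ with $e\leq w$. As the ramification is tame, every place above $s$ comes from a branch. We write $\ord_\iota$ for the corresponding valuation, normalized by $\ord_\iota t_s=1$. The Hasse derivatives extend uniquely to separable algebraic extensions, so they preserve $\mathbf F$ and commute with $\iota$. On Puiseux series, we have
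$$\binom{\theta_s}{m}t_s^\beta=\binom\beta m t_s^\beta.$$
A finite point $s$ is called \emph{singular for $\fb$} if $\iota(\fb)\notin k[[t_s]]$ for some branch $\iota$ at $s$. These points form a finite set $\Sigma$. They are the finite points above which $\fb$ has a pole or $\mathbf F$ is ramified.

\subsection{The number of singular points}
We begin with a dimension count, of the same kind as Bernstein's inequality in positive characteristic \cite{Bav09}.

\begin{lem}\label{lem:sing}
Put $B=r(\tau+1)+1$, and assume that $w\leq p/(B+2)$.
\begin{enumerate}
\item For $s\in\Sigma$, there are a branch $\iota$ at $s$ and $\beta\in\Q$ such that $\ord_\iota\dd{jq}\fb=\beta-jq$ for all sufficiently large $q$ and all $1\leq j\leq B$.
\item The set $\Sigma$ has fewer than $B$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $\iota$ with $\iota(\fb)\notin k[[t_s]]$. Let $\beta\in\frac1e\Z$ be the least exponent occurring in $\iota(\fb)$ that is not in $\N$. Let $\beta'\in[0,pq)$ be the integer congruent to $\beta$ modulo $pq$. The integer $e(\beta'-\beta)$ is a nonzero multiple of $pq$, and it is at least $-e\beta$. For $q$ sufficiently large it is therefore positive, so $\beta'\geq pq/w+\beta$. The digit of $q$ in $\beta$ is then
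$$\lfloor\beta'/q\rfloor\geq p/w-2\geq B.$$
By \eqref{eq:lucas}, $\binom{\beta}{jq}\not\equiv0\bmod p$ for $1\leq j\leq B$. The terms of $\iota(\fb)$ with exponent in $\N$ have their divided derivatives in $k[[t_s]]$, whereas $\beta-jq<0$. This gives (1).

(2) Assume that $\Sigma$ contains $B$ points, and take $q$ such that (1) applies to each of them. Consider a relation $\sum_{j=1}^JP_j\dd{jq}\fb=0$, with $P_j\in k[z]$, $J\leq B$ and $P_J\neq0$. By (1), the polynomial $P_J$ vanishes to order at least $q$ at each of the $B$ points, so $\deg P_J\geq Bq$. Hence the $B^2q$ series
$$z^l\,T^{Bq}\,\dd{jq}f\qquad(0\leq l<Bq,\quad 1\leq j\leq B)$$
have reductions that are linearly independent over $k$. They belong to $V_n^0$ for $n=(\tau+1)Bq-1$. So $B^2q\leq r(\tau+1)Bq$, which is false.
\end{proof}

\subsection{The local theorem}

\begin{thm}\label{thm:local}
There is a constant $C>1$, depending only on $r,\tau,N$, with the following property. In the framework of Section~\ref{sec:frame}, assume that $\fb$ is nonzero and algebraic, and that all the ramification indices of $k(z,\fb)/k(z)$ are at most $p/C$. Then
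\begin{enumerate}
\item $\fb$ has no pole and no ramification above the complement of $S$;
\item $\ord_\iota\fb\geq\min E_s$ for every $s\in S$ and every branch $\iota$ at $s$.
\end{enumerate}
\end{thm}

\begin{proof}
The assumption implies $p\geq C$. By choosing $C$ large enough, we may therefore apply Proposition~\ref{prop:zero} and Lemma~\ref{lem:sing}. In this proof, $\mathrm{O}(1)$ denotes a quantity that may depend on $p$, $f$ and the branch considered, but that is bounded independently of $q$ and $m$. We take $q$ and $\cE$ as in Proposition~\ref{prop:zero}, with $q$ as large as needed.

\medskip
\emph{Step 1: relations between the derivatives of $\fb$.}
Let $\mathbf P\subset\mathbf F$ be the $k(z)$-vector space spanned by all the $\dd m\fb$. Choose a basis of the form $y_i=T^{m_i}\dd{m_i}\fb$, $1\leq i\leq\rho$, and elements $y_i^*\in\mathbf F$ such that $\Tr_{\mathbf F/k(z)}(y_i^*y_j)$ is $1$ for $i=j$ and $0$ otherwise. Then
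\begin{equation}\label{eq:rel}
\dd m\fb=\sum_{i=1}^\rho c_{m,i}y_i,\qquad c_{m,i}=\Tr_{\mathbf F/k(z)}\big(y_i^*\dd m\fb\big).
\end{equation}
The order of $\dd m\fb$ is at least $-m-\mathrm O(1)$ on the branches above $\Sigma$, at least $0$ above the other finite points, and at least $-\mathrm O(1)$ above $\infty$. Put $U=\prod_{s\in\Sigma}(z-s)\in k[z]$. There is thus a nonzero $\Delta\in k[z]$, independent of $m$, such that $\Delta U^mc_{m,i}$ is a polynomial. By Lemma~\ref{lem:sing}, its degree is at most $Bm+\mathrm O(1)$.

\medskip
\emph{Step 2: lifting the relations to $\bE$.}
We may assume that $q\geq m_i$ for all $i$. For $m<pq$, let $x_m$ be the class of $\dd mf$ in $\cE/p\cE$, and put $\tilde y_i=T^{m_i}x_{m_i}$. For $m\leq2q$, the element
$$\Delta U^mT^m\Big(x_m-\sum_ic_{m,i}\tilde y_i\Big)$$
is a section of $\bE(n)$, with $n\leq2q(B+\tau)+\mathrm O(1)\leq pq/(2C_1)$. It is killed by $\varphi$ because of \eqref{eq:rel}, so it is zero by Proposition~\ref{prop:zero}.

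The $k(z)$-span of the $\tilde y_i$ therefore contains $x_m$ for all $m\leq2q$. By the Leibniz rule, it is the generic fiber of a $q$-stable subbundle $\cP$ of $\bE$. Moreover, $\varphi$ maps it isomorphically onto $\mathbf P$.

\medskip
\emph{Step 3: a first estimate.}
Fix $s\in\PP(k)$ and a branch $\iota:\mathbf F\to k((t_s^{1/e}))$. Put
$$\mu=\min\{\ord_\iota\varphi(x)\mid x\in\cP_s\}\in\tfrac1e\Z.$$
Since $x_0$ is a global section of $\cP$, we have $\mu\leq\ord_\iota\fb$. By Lemma~\ref{lem:gen}, $\deg\cP\leq\rho a_1\leq r^2C_1q$. The $\tilde y_i$ are sections of $\cP$ on the affine line, with poles of order $\mathrm O(1)$ at $\infty$. So $\tilde y_1\wedge\dots\wedge\tilde y_\rho$, as a section of $\det\cP$, vanishes at $s$ to order at most $r^2C_1q+\mathrm O(1)$. By Cramer's rule, the coordinates of an element of $\cP_s$ in the basis $(\tilde y_i)$ have order at least $-r^2C_1q-\mathrm O(1)$ at $s$. For $q$ large enough, this gives
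\begin{equation}\label{eq:mu}
-(r^2C_1+1)q\leq\mu\leq q.
\end{equation}

\medskip
\emph{Step 4: $\mu$ belongs to $E_s$.}
Assume that $\mu$ is congruent modulo $pq$ to no element of $E_s$. Let $\Pi$ be given by Lemma~\ref{lem:residue}, applied to the first exterior power. As $\cP$ is a $q$-stable subbundle, $\Pi(\theta_s)\cP_s\subset t_s\cP_s$. Take $x\in\cP_s$ with $\ord_\iota\varphi(x)=\mu$. Then $\varphi(\Pi(\theta_s)x)$ has order at least $\mu+1$. But it equals $\Pi(\theta_s)\varphi(x)$, which has order $\mu$ because $\Pi(\mu)$ is a unit. This is a contradiction.

Hence, for some $\varepsilon\in E_s$, the integer $eN(\mu-\varepsilon)$ is divisible by $pq$. By \eqref{eq:mu}, its usual absolute value is at most
$$\frac pC\,N(r^2C_1+1+N)\,q,$$
which is less than $pq$ for a suitable $C$. So $\mu=\varepsilon$.

\medskip
Since $\mu\leq\ord_\iota\fb$, assertion (2) follows. If $s\notin S$, then $\mu=0$. Moreover, $x_q\in\cP_s$ because $T$ does not vanish at $s$. Thus $\ord_\iota\dd q\fb\geq0$ for every branch at $s$ and for infinitely many $q$. By Lemma~\ref{lem:sing}\,(1), $s\notin\Sigma$. This proves (1).
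\end{proof}

\begin{ex}\label{ex2}
We return to Example~\ref{ex1}, for which $C$ is an absolute constant. Assume that $\fb$ is algebraic, with ramification indices at most $p/C$. By Theorem~\ref{thm:local}, it has no pole and it vanishes above $\infty$. Then $\fb=0$, which contradicts $u_0=1$. So $\fb$ is transcendental or has a ramification index greater than $p/C$, as announced in the introduction.
\end{ex}

\section{Equations over number fields}\label{sec:global}

Let $K$ be a number field and let $f\in K[[z]]$ be a nonzero solution of a linear differential equation over $K(z)$. Let $L\in K(z)[\partial]$ be its monic minimal operator, of order $r$. For each unramified prime $\p$ of $K$, we fix an embedding $K\to F$ that induces $\p$. We say that $L$ is \emph{solvable at $\p$} if its image is solvable. We will use the following known results.
\begin{itemize}
\item (Katz \cite[Theorem 13.0]{Kat70}) If the $p$-curvature of $L$ is nilpotent at almost all primes, then $L$ is Fuchsian with rational exponents.
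\item (Andr\'e, Chudnovsky, Katz; see \cite{And89,DGS94}) The minimal operator of a $G$-function is Fuchsian with rational exponents.
\item (D.~V. and G.~V. Chudnovsky \cite{CC85}; see also \cite{Bos01}) A connection of rank one on a curve over a number field, whose $p$-curvature vanishes at almost all primes, has algebraic solutions.
\end{itemize}

\subsection{The $p$-curvature}

\begin{thm}\label{thm:curv}
Assume that $L$ is Fuchsian with rational exponents, which is the case if $f$ is a $G$-function. There is a constant $C_f>1$ with the following property. Let $\p$ be a prime at which $f$ is integral and $L$ is solvable. If $\fb$ is algebraic, with ramification indices at most $p/C_f$, then some $r$ conjugates of $\fb$ have a nonzero Wronskian. In particular, the $p$-curvature of $L$ modulo $\p$ vanishes.
\end{thm}

\begin{proof}
The assumption implies $p\geq C_f$, so we may discard finitely many primes. Choose a monic separable polynomial $T\in K[z]$, of degree $\tau\geq1$, that vanishes at the finite singularities of $L$. Choose $N$ such that the exponents at the roots of $T$ and at $\infty$ lie in $\frac1N\Z\cap[-N,N]$. We may assume that $p>\max(r,N)$, that $T$ and $L$ can be reduced modulo $\p$, that $\overline T$ is separable, and that $\fb\neq0$. The series $f,\dots,f^{(r-1)}$ remain linearly independent over $F(z)$. So Theorem~\ref{thm:local} applies, with $r,\tau,N$ independent of $\p$.

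Let $\Omega$ be the Galois closure of $k(z,\fb)$ over $k(z)$, and let $\Gamma$ be its Galois group. This extension is tame, and unramified outside $S$. For $y\in\Omega$, let $h(y)$ be the degree of the divisor of poles of $y$, divided by $[\Omega:k(z)]$. The height $h$ is subadditive for sums and products, is invariant under inversion, and equals the degree on $k(z)$. Let $W\subset\Omega$ be the $k$-span of the conjugates of $\fb$. By Theorem~\ref{thm:local}, the derivative $y^{(i)}$ of an element of $W$ has poles only above $S$, where its normalized order is at least $-N-i$. Hence
\begin{equation}\label{eq:height}
h(y^{(i)})\leq(\tau+1)(N+r)\qquad(y\in W,\quad0\leq i\leq r).
\end{equation}

Assume that $\fb,\dots,\fb^{(r-1)}$ are linearly dependent over $k(z)$. Write $\fb^{(j)}=\sum_{i<j}c_i\fb^{(i)}$, with $c_i\in k(z)$ and $j<r$ minimal. By Galois theory, the matrix $(\gamma\fb^{(i)})_{\gamma\in\Gamma,\,i<j}$ has rank $j$. Cramer's rule and \eqref{eq:height} then bound the degrees of the $c_i$ independently of $\p$. So the reductions of the series $z^lf^{(i)}$, for $i<r$ and $0\leq l\leq l_0$, are linearly dependent over $k$, where $l_0$ does not depend on $\p$. These finitely many series are linearly independent over $K$, so some maximal minor of the matrix of their coefficients is nonzero. This leaves only finitely many possibilities for $\p$, which we discard.

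The matrix $(\gamma\fb^{(i)})_{\gamma\in\Gamma,\,i<r}$ thus has rank $r$, which is the first assertion. The conjugates of $\fb$ are killed by $\overline L$ and by $\partial^p$. The remainder of the right division of $\partial^p$ by $\overline L$ has order less than $r$ and kills them all, so it is zero. This means that the $p$-curvature vanishes.
\end{proof}

\subsection{The degree}
To pass from the ramification to the degree, we use Jordan's theorem for groups of order prime to $p$. A similar use of it is made by Esnault and Langer \cite{EL13}.

\begin{thm}\label{thm:degree}
Assume that $L$ is solvable at almost all primes and that $f$ is transcendental over $K(z)$. Then there exists $c>0$ such that $d_\p(f)\geq cp$ for every prime $\p$ at which $f$ is integral.
\end{thm}

\begin{proof}
If $L$ is solvable at $\p$, then $|m!\,g_{m,i}|\to0$. So the $p$-curvature of $L$ is nilpotent at almost all primes, and $L$ is Fuchsian with rational exponents. Let $C_f$ be given by Theorem~\ref{thm:curv}. Since $d_\p(f)\geq1$, it suffices to prove that the set $\mathcal S$ of primes at which $f$ is integral, $L$ is solvable and $d_\p(f)\leq p/C_f$ is finite. Assume that it is infinite.

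Let $\p\in\mathcal S$, and keep the notations $\Omega,\Gamma,W$ of the previous proof. We first check that $\dim_kW=r$. Any $r+1$ elements of $M\cap\cB^0$ have reductions that are linearly dependent over $k(z)$. As $\fb,\dots,\fb^{(r-1)}$ are independent, there are $b_{m,i}\in k(z)$ such that
$$\dd my=\sum_{i<r}b_{m,i}y^{(i)}$$
for $y=\fb$, and hence for all $y\in W$. Let $y_1,\dots,y_r\in W$ have a nonzero Wronskian, and let $y\in W$. There are $\lambda_j\in\Omega$ such that $\dd my=\sum_j\lambda_j\dd my_j$ for $m<r$, and therefore for all $m$. Applying $\dd n$ to these equalities, we obtain by induction on $n\geq1$ that $\sum_j(\dd n\lambda_j)\dd my_j=0$ for all $m$, and so that $\dd n\lambda_j=0$. Thus $\lambda_j\in k$, as required.

The group $\Gamma$ embeds in $\mathrm{GL}(W)\simeq\mathrm{GL}_r(k)$. It permutes faithfully fewer than $p$ conjugates, so its order is prime to $p$. By Jordan's theorem, which holds for such groups because their representations lift to characteristic zero, $\Gamma$ has an abelian subgroup $\Gamma_0$ of index bounded in terms of $r$. We may choose the basis $y_1,\dots,y_r$ of $W$ to consist of eigenvectors of $\Gamma_0$. Each $v_j=y_j'/y_j$ is fixed by $\Gamma_0$, so it has bounded degree over $k(z)$. It has bounded height by \eqref{eq:height}. Hence it is a root of a nonzero polynomial of $k[z][X]$ whose total degree is bounded independently of $\p$.

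We now take ultraproducts along a nonprincipal ultrafilter on $\mathcal S$. The fields $k$ give an algebraically closed field $\mathbf k$ of characteristic zero that contains $K$. The fields $\Omega$ give a differential extension of $\mathbf k(z)$. In this extension, $L$ has solutions $y_1,\dots,y_r$ with nonzero Wronskian, whose logarithmic derivatives are algebraic over $\mathbf k(z)$. The matrix $(y_j^{(i)}/y_j)$ is invertible and has algebraic entries. As a gauge transformation, it makes the companion system of $L$ diagonal. So the identity component of the differential Galois group of $L$ over $\mathbf k(z)$ is a torus.

The differential Galois group is compatible with extensions of algebraically closed fields of constants, so the same holds over $\overline\Q(z)$. Therefore, on a finite cover of $\PP$ defined over a number field, the connection attached to $L$ is a direct sum of connections of rank one. At almost all primes, their $p$-curvatures are nilpotent, and hence zero. By the theorem of the Chudnovskys, all the solutions of $L$ are algebraic. This contradicts the transcendence of $f$.
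\end{proof}

\section{Application to transcendence and periodicity}\label{sec:appli}

Let $\mathcal A$ be the set of series in $K[[z]]$ that are killed by a nonzero operator over $K(z)$ which is solvable at almost all primes. Solvability is preserved by direct sums, tensor products and subquotients of differential modules. So $\mathcal A$ is a ring, and the minimal operator of a nonzero element of $\mathcal A$ is solvable at almost all primes. The ring $\mathcal A$ contains
\begin{itemize}
\item the series of Case P, since equations coming from geometry are solvable at almost all primes \cite[Chapter V, Appendix]{And89};
\item the series of Case D, which satisfy Picard--Fuchs equations \cite{Chr85};
\item the series of Case A, by Lemma~\ref{lem:order2}.
\end{itemize}
The next statement therefore holds unconditionally for all polynomials in series taken from these three families.

\begin{cor}
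Let $f\in\mathcal A$ be integral at infinitely many primes, and let $\p$ range over these primes. Exactly one of the following holds.
\begin{enumerate}
\item The series $f$ is algebraic of some degree $d$, and $d_\p(f)=d$ for almost all $\p$.
\item The series $f$ is transcendental, and there is $c>0$ such that $d_\p(f)\geq cp$ for all $\p$.
\end{enumerate}
In particular, if the sequence of coefficients of $f$ is ultimately periodic modulo infinitely many primes, then $f$ is rational.
\end{cor}

\begin{proof}
If $f$ is transcendental, we apply Theorem~\ref{thm:degree}. If $f$ is algebraic, its minimal polynomial in $K[z,X]$ is absolutely irreducible, because $K$ is algebraically closed in $K((z))$. It remains absolutely irreducible, with the same degree in $X$, modulo almost all primes. This gives (1). Finally, if the coefficients are ultimately periodic modulo $\p$, then $d_\p(f)=1$. If this happens for infinitely many $\p$, we are in case (1) with $d=1$.
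\end{proof}

\begin{thebibliography}{ABD19}

\bibitem[AB13]{AB13} B.~Adamczewski and J.~P. Bell. Diagonalization and rationalization of algebraic Laurent series. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46:963--1004, 2013.

\bibitem[ABC26]{ABC26} B.~Adamczewski, A.~Bostan, and X.~Caruso. Diagonals and algebraicity modulo $p$: a sharper degree bound. arXiv:2601.14920, 2026.

\bibitem[ABD19]{ABD19} B.~Adamczewski, J.~P. Bell, and \'E.~Delaygue. Algebraic independence of $G$-functions and congruences ``\`a la Lucas''. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 52:515--559, 2019.

\bibitem[AGS98]{AGS98} J.-P. Allouche, D.~Gouyou-Beauchamps, and G.~Skordev. Transcendence of binomial and Lucas' formal power series. \emph{J. Algebra}, 210:577--592, 1998.

\bibitem[And89]{And89} Y.~Andr\'e. \emph{$G$-functions and geometry}. Aspects of Mathematics E13. Vieweg, 1989.

\bibitem[Bav09]{Bav09} V.~V. Bavula. Dimension, multiplicity, holonomic modules, and an analogue of the inequality of Bernstein for rings of differential operators in prime characteristic. \emph{Represent. Theory}, 13:182--227, 2009.

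\bibitem[BB85]{BB85} D.~Bertrand and F.~Beukers. \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 18:181--192, 1985.

\bibitem[Beu02]{Beu02} F.~Beukers. On Dwork's accessory parameter problem. \emph{Math. Z.}, 241:425--444, 2002.

\bibitem[Bos01]{Bos01} J.-B. Bost. Algebraic leaves of algebraic foliations over number fields. \emph{Publ. Math. IH\'ES}, 93:161--221, 2001.

\bibitem[CC85]{CC85} D.~V. Chudnovsky and G.~V. Chudnovsky. Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations. In \emph{Number theory (New York, 1983--84)}, Lecture Notes in Math. 1135, pages 52--100. Springer, 1985.

\bibitem[CD94]{CD94} G.~Christol and B.~Dwork. Modules diff\'erentiels sur des couronnes. \emph{Ann. Inst. Fourier}, 44:663--701, 1994.

\bibitem[CFV25]{CFV25} X.~Caruso, F.~F\"urnsinn, and D.~Vargas-Montoya. Galois groups of reductions modulo $p$ of D-finite series. arXiv:2504.09429, 2025.

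\bibitem[Chr85]{Chr85} G.~Christol. Diagonales de fractions rationnelles et \'equations de Picard--Fuchs. \emph{Groupe d'\'etude d'analyse ultram\'etrique}, 12, expos\'e 13, 1984--85.

\bibitem[Del84]{Del84} P.~Deligne. Int\'egration sur un cycle \'evanescent. \emph{Invent. Math.}, 76:129--143, 1984.

\bibitem[DGS94]{DGS94} B.~Dwork, G.~Gerotto, and F.~J. Sullivan. \emph{An introduction to $G$-functions}. Annals of Mathematics Studies 133. Princeton University Press, 1994.

\bibitem[DR80]{DR80} B.~Dwork and P.~Robba. Effective $p$-adic bounds for solutions of homogeneous linear differential equations. \emph{Trans. Amer. Math. Soc.}, 259:559--577, 1980.

\bibitem[EL13]{EL13} H.~Esnault and A.~Langer. On a positive equicharacteristic variant of the $p$-curvature conjecture. \emph{Doc. Math.}, 18:23--50, 2013.

\bibitem[Fur67]{Fur67} H.~Furstenberg. Algebraic functions over finite fields. \emph{J. Algebra}, 7:271--277, 1967.

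\bibitem[Kat70]{Kat70} N.~M. Katz. Nilpotent connections and the monodromy theorem: applications of a result of Turrittin. \emph{Publ. Math. IH\'ES}, 39:175--232, 1970.

\bibitem[Lan75]{Lan75} S.~G. Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.}, 101:88--110, 1975.

\bibitem[LSZ19]{LSZ19} G.~Lan, M.~Sheng, and K.~Zuo. Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups. \emph{J. Eur. Math. Soc.}, 21:3053--3112, 2019.

\bibitem[vdP93]{vdP93} A.~J. van der Poorten. Power series representing algebraic functions. In \emph{S\'eminaire de Th\'eorie des Nombres, Paris, 1990--91}, Progr. Math. 108, pages 241--262. Birkh\"auser, 1993.

\bibitem[VM21]{VM21} D.~Vargas-Montoya. Alg\'ebricit\'e modulo $p$, s\'eries hyperg\'eom\'etriques et structures de Frobenius fortes. \emph{Bull. Soc. Math. France}, 149:439--477, 2021.

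\bibitem[WS89]{WS89} C.~F. Woodcock and H.~Sharif. On the transcendence of certain series. \emph{J. Algebra}, 121:364--369, 1989.

\bibitem[Zag09]{Zag09} D.~Zagier. Integral solutions of Ap\'ery-like recurrence equations. In \emph{Groups and symmetries}, CRM Proc. Lecture Notes 47, pages 349--366. Amer. Math. Soc., 2009.

\end{thebibliography}
\end{document}
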